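\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amsfonts}

\def\R{\mathbf{R}}
\def\C{\mathbf{C}}
\def\Z{\mathbf{Z}}
\def\SL{\mathrm{SL}}
\def\SU{\mathrm{SU}}
\def\noi{\noindent}
\renewcommand\d{\mathrm{d}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\bar{\overline}
\newtheorem{thrm}{Theorem}
\newtheorem{prpstn}{Proposition}
\newtheorem{lmm}{Lemma}
\newtheorem{crllr}{Corollary}
\theoremstyle{remark}
\newtheorem{rmrk}{Remark}

\title{\bf Density minimization for symmetric convex discs:
A proof of the Reinhardt conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract} \noi
The packing density is minimized over centrally symmetric convex discs of the plane.
The minimum is shown to be $(8-4\sqrt2-\ln 2)/(2\sqrt2-1)$, and to be attained only by
the affine images of the smoothed octagon, as conjectured by Reinhardt in 1934.
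The smoothed octagon is a broken extremal of an optimal control problem. An arbitrary
competitor is cut at four times, and each piece is compared with a field of hyperbolic
arcs. The boundary terms add up to a Hermitian form which, for a suitable position of
the cuts, is controlled by convexity. The proof is not computer assisted.\\

\noi\textbf{Keywords.} Reinhardt conjecture, smoothed octagon, packing density,
critical determinant, sufficient conditions for broken extremals\\

\noi\textbf{MSC classification.} 52C15, 11H31, 49K15
\end{abstract}

\section{Introduction} \label{s1}
The problem studied in this paper is
\[ \delta(K) := \frac{|K|}{4\Delta(K)} \to \min, \]
where $K$ ranges over the convex discs of the plane (compact convex sets with nonempty
interior) that are symmetric about the origin. Here $|K|$ is the area, and the critical
determinant $\Delta(K)$ is the least covolume of a lattice having no nonzero point in
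the interior of $K$. The affine invariant $\delta(K)$ is the density of the best lattice
packing of $K$. By a theorem of Fejes T\'oth \cite{fejes}, no packing of congruent
copies of $K$ does better. One is thus looking for the symmetric disc that packs worst.

The circle, with $\delta=\pi/\sqrt{12}=0.9068\ldots$, is not the answer. Reinhardt
\cite{reinhardt}, and later Mahler \cite{mahler-1947}, rounded the corners of a regular
octagon by arcs of hyperbolas. The resulting \emph{smoothed octagon} has density
\begin{equation} \label{eq1.1}
  \delta_* := \frac{8-4\sqrt2-\ln 2}{2\sqrt2-1} = 0.902414\ldots,
\end{equation}
and both authors conjectured that this value is the minimum. We prove the conjecture,
together with uniqueness of the minimizer up to linear maps. (See
Corollary~\ref{cor}.)

Lower bounds were obtained by Mahler \cite{mahler-1946} ($\sqrt3/2$), Ennola
\cite{ennola} ($0.8813$) and Tammela \cite{tammela} ($0.8926$); to our knowledge, the
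last one had not been improved since 1970. Nazarov \cite{nazarov} proved that the
smoothed octagon is a local minimizer. Hales \cite{hales-2011,hales-2017} turned the
question into an optimal control problem on the tangent bundle of $\SL(2,\R)$, for which
the smoothed octagon is a bang-bang extremal with four switchings per period. More
recently, Hales and Vajjha \cite{hales-vajjha} analyzed the chattering near the singular
locus of this problem and proved that a minimizer is a smoothed polygon, bounded by
finitely many segments and hyperbolic arcs. Their theorem does not bound the number of
arcs, and infinitely many smoothed polygons satisfy the maximum principle.

What is needed is therefore a sufficient condition. For broken extremals, conditions of
this kind are given in \cite{agrachev-2002,noble}; see \cite{agrachev-motta} for recent
developments. Another example is the treatment of $\mathrm{L}^1$-minimization by
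Chen, Caillau and Chitour \cite{ccc}. These authors eliminate the direction of the
control by means of polar coordinates. They then cut a competitor at the switching
surface, compare each piece with a field of smooth extremals through the
Poincar\'e--Cartan form, and add up the boundary terms. Their theorem is local and is not
invoked here, but our argument resembles theirs, with two differences that make it global. First,
a remote competitor has no reason to cross the switching surfaces as the octagon does, so
the cuts are defined by a monotone function of pairs of states. Second, the boundary
terms no longer cancel. They form a Hermitian form, whose main negative direction is
bounded by convexity once the cuts are positioned by a winding argument. The use of
several interlacing critical hexagons goes back to the lower bounds cited above.
Hyperbolic links and $\SU(1,1)$ coordinates appear in \cite{hales-2011,hales-vajjha}.

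In section~\ref{s2}, the area is written as an action on a Hermitian quadric and the cuts
are defined. In section~\ref{s3}, the action between two cuts is bounded from below in
terms of the endpoints alone. These bounds are glued in section~\ref{s4}, where the
conjecture is proved. The exact constants of the smoothed octagon are gathered in an
appendix. In all inequalities, decimal constants are rounded in the safe direction.

\section{Hermitian structure of the problem} \label{s2}
We identify the plane with $\C$, and set $u\times u':=\Im(\bar u u')$ and
$\omega:=e^{i\pi/3}$. Consider the following assumptions on a symmetric convex disc $K$.
\begin{itemize}
\item[(A0)] There is a $C^1$ curve $g:\R\to\SL(2,\R)$ such that
$g(t+1)w=g(t)(\omega w)$ for all $t\in\R$ and $w\in\C$.
\item[(A1)] The curve $u(t):=g(t)1$ has nonvanishing derivative, and runs once
counterclockwise along $\partial K$ for $t\in[0,6]$.
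\end{itemize}
The six points $u_j(t):=u(t+j)=g(t)\omega^j$ are then the vertices of an inscribed
affinely regular hexagon of constant area. Apart from the density (\ref{eq1.1}) of the
smoothed octagon, the next statement is the only result we take from the literature. It
is the classical reduction of the problem; for the present formulation, including the
regularity of $g$, see \cite{hales-2011,hales-2017,hales-vajjha}.

\begin{thrm}[Reinhardt \cite{reinhardt}, Mahler \cite{mahler-1947}] \label{thm1}
The minimum of $\delta$ is attained. After a dilation, every minimizer $K$ satisfies
(A0)-(A1) and $\delta(K)=|K|/\sqrt{12}$.
\end{thrm}

\noi From now on (A0)-(A1) are assumed. For $v=(z,n)$ and $v'=(z',n')$ in $\C^2$, let
\[ \langle v,v'\rangle:=\bar z z'-\bar n n',\quad [v,v']:=zn'-nz',\quad
   \Pi(v):=z+\bar n, \]
so that
\begin{equation} \label{eq2.1}
  \Pi(\omega^j v)\times\Pi(\omega^j v')
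  =\Im\langle v,v'\rangle-\Im(\omega^{2j}[v,v']).
\end{equation}
Write $g(t)w=z(t)w+\bar{n(t)}\,\bar w$ and $v(t):=(z(t),n(t))$. Then
\[ \langle v,v\rangle=1,\quad v(t+1)=\omega v(t),\quad u_j=\Pi(\omega^j v). \]
Replacing $K$ by its image under an element of $\SL(2,\R)$ amounts to applying an element
of $\SU(1,1)$ to $v$; we call this a change of frame. It preserves both forms, and can
send any vector with positive Hermitian square to any other with the same square. Define
\[ W(t,t'):=\langle v(t),v(t')\rangle,\quad
   A(t,t'):=\int_t^{t'}\Im\langle v,\d v\rangle. \]
Summing (\ref{eq2.1}) over $j=0,1,2$, one gets
\begin{equation} \label{eq2.2}
  \Im W(t,t')=\frac13\sum_{j=0}^2 u_j(t)\times u_j(t'),\quad
  A(t,t')=\frac13\sum_{j=0}^2\int_t^{t'}u_j\times\d u_j.
\end{equation}
In particular, $|K|=3A(t,t+1)$. The form $\Im\langle v,\d v\rangle$ plays the part of the
Poincar\'e--Cartan form, and we call $A$ the action.

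\begin{lmm} \label{lem1}
Let $t<t'\leq t+1$. In a suitable frame,
\begin{equation} \label{eq2.3}
  v(t)=(m-ih,\nu),\quad v(t')=(m+ih,\nu),\quad h>0,\ m>0,
\end{equation}
so that $W(t,t')=1-2h^2+2imh$ and $|W|^2=1+4h^2|\nu|^2$. In this frame, the functions
$\Im(\omega^{-j}u_j)$ and $y:=\Im z$ have positive derivatives on $[t,t']$.
\end{lmm}

\begin{proof}
Let $d:=v(t')-v(t)$. The chord of the arc $u_j([t,t'])$ is $c_j=\Pi(\omega^jd)$, and
$c_j\times c_{j+1}=\frac{\sqrt3}{2}\langle d,d\rangle$. These arcs follow each other on a
symmetric convex curve. So the arguments $\theta_j$ of their chords are nondecreasing,
with $\theta_{j+3}=\theta_j+\pi$, and $\langle d,d\rangle\geq0$. In case of equality,
three consecutive $\theta_j$ would coincide, and the corresponding arcs would lie on one
segment of $\partial K$. This is impossible, as three consecutive vertices of an affinely
regular hexagon are not collinear.

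One can thus take $d=(2ih,0)$ with $h>0$. Since $v(t)$ and $v(t')$ have the same square,
they have the form (\ref{eq2.3}) with $m$ real, and $m>0$ because $\Im W>0$ by
(\ref{eq2.2}). Now $c_j=2ih\omega^j$. The direction of a tangent to the $j$-th arc lies
between those of $c_{j-1}$ and $c_{j+1}$, hence within $\pi/3$ of that of $c_j$. So
$\Im(\omega^{-j}\dot u_j)>0$, and $\dot y$ is the mean of these numbers over $j=0,1,2$.
\end{proof}

\noi The cuts are defined by means of the function
\[ \ell(t,t'):=\Im\big(e^{-i\pi/12}W(t,t')\big). \]

\begin{prpstn} \label{prop1}
For $t\leq t'\leq t+1$,
\begin{equation} \label{eq2.4}
  1/2\leq\Re W\leq1,\quad 0\leq\Im W\leq\sqrt3/2,\quad |W|\geq1.
\end{equation}
For every $t_0$, there is a unique subdivision $t_0<t_1<t_2<t_3<t_4=t_0+1$ such that the
four numbers $\ell(t_r,t_{r+1})$ are equal. It depends continuously on $t_0$.
\end{prpstn}

\begin{proof}
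One has $\Re W=1-\langle d,d\rangle/2$. By Lemma~\ref{lem1}, its partial derivatives in
$t$ and $t'$ are $2h\dot y(t)>0$ and $-2h\dot y(t')<0$. The linear form
$u(t)\times\cdot$ has the same value at $u(t+1)$ and $u(t+2)$. By convexity, it reaches
its maximum on $\partial K$ between these points, and it is nondecreasing along
$u([t,t+1])$. So $\Im W$ is nondecreasing in $t'$ and, likewise, nonincreasing in $t$. As
$W(t,t)=1$ and $W(t,t+1)=\omega$, (\ref{eq2.4}) follows.

It also follows that $\ell(t,t')$ increases strictly when $[t,t']$ is enlarged, while
$\ell(t,t)$ is constant. Among the possibly degenerate subdivisions that maximize
$\min_r\ell(t_r,t_{r+1})$, take one for which the fewest intervals attain the minimum.
All four values are then equal; otherwise, a minimal interval could be slightly enlarged
at the expense of a nonminimal neighbour. In particular no interval is degenerate. If
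another subdivision had the same (respectively a larger) common value, its points would
be, by induction, the same (respectively strictly larger). As $t_4$ is fixed, uniqueness
follows. Continuity is a consequence of uniqueness and compactness.
\end{proof}

\section{Comparison with the field of hyperbolic arcs} \label{s3}
Fix $t<t'\leq t+1$ and use the frame of Lemma~\ref{lem1}. We parameterize the curve by
$y\in[-h,h]$, denote $'=\d/\d y$, and write
\[ v=(m+b+iy,\nu+\eta),\quad b\in\R,\quad \eta\in\C. \]
In orthonormal coordinates centered at the midpoint of its chord, the $j$-th arc has
outward normal coordinate $b_j$ and tangential coordinate $T_j=y+\sigma_j$, where
\[ b_j=b+\Re(\omega^{-2j}\bar\eta),\quad
   \sigma_j=\Im(\omega^{-2j}\bar\eta)=\frac{b_{j+1}-b_{j-1}}{\sqrt3}
   \quad (j \bmod 3). \]
By convexity, $b_j$ is a concave function of $T_j\in[-h,h]$ that vanishes at both ends.
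According to (\ref{eq2.2}),
\begin{equation} \label{eq3.1}
  A(t,t')=\Im W+\int_{-h}^h I\,\d y,\quad I:=\frac23\sum_{j=0}^2 b_jT_j'\geq0.
\end{equation}
Set $Y:=h^2-y^2$. The constraint $\langle v,v\rangle=1$ reads
\begin{equation} \label{eq3.2}
  Y=2mb+b^2-2\Re(\bar\nu\eta)-|\eta|^2.
\end{equation}
Moreover,
\[ b_0+b_1+b_2=3b,\quad b_0b_1+b_1b_2+b_2b_0=\tfrac34(4b^2-|\eta|^2). \]
For $|y|<h$, one therefore has $b>0$ and $f:=|\eta|/(2b)\in[0,1]$.

\begin{rmrk}
When two of the three arcs are segments, $f=1$ and $I=2b$. If in addition $\eta$ is
opposite in direction to $\nu$, (\ref{eq3.2}) becomes the equation of a hyperbola,
$Y=(m+2|\nu|)I-3I^2/4$. These arcs, indexed by $W$, form our comparison field. The four
arcs of the smoothed octagon belong to it.
\end{rmrk}

\noi Starred quantities refer to the arcs of the octagon; they are explicit constants,
listed in appendix~\ref{sa}. Define $\chi>0$ by $\coth\chi=5/2+3\sqrt2$, and let
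\[ P:=m+\frac{2\,(m\cosh\chi-\sqrt{1-h^2})}{\sinh\chi}\cdot \]
This is an upper bound for $m+2|\nu|$ which is affine in $m$ and exact for the octagon.

\begin{prpstn} \label{prop2}
If $|\ell(t,t')|\leq0.003$, then
\[ A(t,t')\geq A_*+\alpha\Im(W-W_*)-\beta\Re(W-W_*)-0.6\,(\ell-\ell_*)^2, \]
where $A_*=\delta_*/\sqrt{12}$, $\alpha=0.90353\ldots$ and $\beta=0.46981\ldots$
\end{prpstn}

\begin{lmm} \label{lem2}
If $h\leq0.133$, then $I\geq\frac23\big(P-\sqrt{P^2-3Y}\big)$ for $|y|<h$.
\end{lmm}

\begin{proof}
Let $c:=\sqrt{1-h^2}=\sqrt{m^2-|\nu|^2}\geq0.991$. By the reversed Cauchy--Schwarz
inequality and the concavity of the square root, for any $f\in[0,1]$,
\[ m\cosh\chi-|\nu|f\sinh\chi\geq c\sqrt{1+(1-f^2)\sinh^2\chi}
   \geq c+c(1-f^2)(\cosh\chi-1). \]
Since $2c\tanh(\chi/2)\geq c\tanh\chi>0.14$, we get
\begin{equation} \label{eq3.3}
  P\geq m+2|\nu|f+0.14\,(1-f^2),
\end{equation}
and in particular $P\geq1.13$. It is enough to find $\tilde I\in(0,I]$ such that
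\begin{equation} \label{eq3.4}
  Y/\tilde I+3\tilde I/4\leq P,
\end{equation}
for $\tilde I$ then lies between the roots of $3X^2/4-PX+Y$.

Set $J_{jk}:=b_jb_k'-b_kb_j'$ and
\[ \mu_j:=b_jT_j'-\sigma_jb_j'=b_j+(J_{j,j+1}+J_{j-1,j})/\sqrt3. \]
Then
\begin{equation} \label{eq3.5}
  I=2b+\frac{2}{3\sqrt3}(J_{01}+J_{12}+J_{20})=b+\frac13(\mu_0+\mu_1+\mu_2).
\end{equation}
Concavity gives $(h+T_j)b_j'\leq b_jT_j'$ and $-(h-T_j)b_j'\leq b_jT_j'$, that is
\[ -\frac{\mu_j}{h-y}\leq b_j'\leq\frac{\mu_j}{h+y}\cdot \]
Hence $\mu_j\geq0$ and $I\geq b$. If $b_j$ vanishes at an interior point, it vanishes
identically and so does $\mu_j$. At the point under consideration, let $M$ be the largest
of the ratios $\mu_j/b_j$ with $b_j>0$, and let $\rho:=Y/(2b)$. One has
\[ |J_{jk}|\leq Mb_jb_k\Big(\frac1{h+y}+\frac1{h-y}\Big)=\frac{Mh}{\rho b}\,b_jb_k. \]
Inserting this in the expression of $\mu_j$ yields $M\leq1+\sqrt3Mh/\rho$. Suppose
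$\rho\geq1/2$. Then $M/\rho\leq1/(\rho-\sqrt3h)$, and (\ref{eq3.5}) gives
\[ I\geq I_1:=2b\big(1-\varepsilon(1-f^2)\big),\quad
   \varepsilon:=\frac{h}{\sqrt3\rho-3h}<1. \]
Consequently,
\begin{equation} \label{eq3.6}
  \frac{Y}{I_1}\leq\rho+\frac{\rho\varepsilon}{1-\varepsilon}(1-f^2)
  =\rho+\frac{\rho h}{\sqrt3\rho-4h}(1-f^2).
\end{equation}
The last fraction decreases with $\rho$. It is at most $0.2$ for $\rho\geq1/2$, and at
most $0.117$ for $\rho\geq0.9$.

If $\rho\leq0.9$, then $I\geq Y/1.1$: this follows from $I\geq b$ when $\rho\leq1/2$, and
from (\ref{eq3.6}) otherwise. As $Y<0.018$, $\tilde I:=Y/1.1$ satisfies (\ref{eq3.4}).

If $\rho\geq0.9$, then $2b<0.02$. Maximizing the right-hand side of (\ref{eq3.2}) over
the direction of $\eta$, one finds
\[ \rho\leq m+2|\nu|f-\tfrac32b+2b(1-f^2). \]
Since $I_1\leq2b$, this inequality together with (\ref{eq3.6}) and (\ref{eq3.3}) shows
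that $\tilde I:=I_1$ satisfies (\ref{eq3.4}).
\end{proof}

\begin{proof}[Proof of the Proposition]
By (\ref{eq2.4}), $\Re(e^{-i\pi/12}W)\geq\sqrt{1-\ell^2}$. So $\Re W\geq0.965$ and
$h\leq0.133$. Integrating the inequality of Lemma~\ref{lem2}, we obtain
\[ A\geq\Im W+\tfrac23Ph\,\Phi(\xi),\quad \xi:=\sqrt3h/P<1, \]
where
\[ \Phi(\xi):=\int_{-1}^1\!\big(1-\sqrt{1-\xi^2(1-s^2)}\big)\d s
   =1-\frac{1-\xi^2}{\xi}\operatorname{artanh}\xi
   =\sum_{k\geq1}\frac{2\xi^{2k}}{4k^2-1}\cdot \]
Write $\Re W=\cos\theta$ with $h=\sin(\theta/2)$. Then
\begin{equation} \label{eq3.7}
  Ph=(3+3\sqrt2)\Im W-\frac{\sin\theta}{\sinh\chi}\,,\quad
  \Im W=\frac{\ell+\sin(\pi/12)\cos\theta}{\cos(\pi/12)}\leq0.272,
\end{equation}
so $Ph<2$. Let
\[ U:=Ph(\xi-\xi_*)=\tfrac{\sqrt3}2(1-\cos\theta)-\xi_*Ph. \]
As $\Phi''\geq4/3$,
\[ A\geq\Big(\Im W+\tfrac23\Phi(\xi_*)Ph+\tfrac23\Phi'(\xi_*)U\Big)+\tfrac29U^2. \]
The bracket is affine in $(\Im W,\cos\theta,\sin\theta)$, and takes the value $A_*$ at
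$W_*$ by (\ref{eqa.1}). With $\gamma:=\xi_*\Phi'(\xi_*)-\Phi(\xi_*)$ and
$\alpha:=1-2(1+\sqrt2)\gamma$, it is equal to
\[ A_*+\alpha\Im(W-W_*)-\frac{\Phi'(\xi_*)}{\sqrt3}(\cos\theta-\cos\theta_*)
   +\frac{2\gamma}{3\sinh\chi}(\sin\theta-\sin\theta_*). \]
Setting $E:=|e^{i\theta}-e^{i\theta_*}|$, one has the identity
\[ \sin\theta-\sin\theta_*=-\cot\theta_*(\cos\theta-\cos\theta_*)
   -\frac{E^2}{2\sin\theta_*}\cdot \]
With $\beta:=\Phi'(\xi_*)/\sqrt3+2\gamma\cot\theta_*/(3\sinh\chi)$ and the values of
Tab.~\ref{tab1}, it follows that
\[ A\geq A_*+\alpha\Im(W-W_*)-\beta\Re(W-W_*)-0.174\,E^2+\tfrac29U^2. \]
Finally, $U$ vanishes at $W_*$, so (\ref{eq3.7}) gives
\[ U=-k_1(\cos\theta-\cos\theta_*)+k_2(\sin\theta-\sin\theta_*)-k_3(\ell-\ell_*) \]
with $k_1=1.198\ldots$, $k_2=1.1440\ldots$ and $k_3=1.286\ldots$ The first two terms
have the same sign, hence $1.144\,E\leq|U|+1.287\,|\ell-\ell_*|$. By Cauchy--Schwarz,
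\[ 0.174\,E^2\leq\frac{0.174}{1.144^2}\Big(\frac92+\frac{1.287^2}{0.6}\Big)
   \Big(\frac29U^2+0.6\,(\ell-\ell_*)^2\Big), \]
and the numerical factor in front of the last bracket is less than $0.97$.
\end{proof}

\section{Global optimality of the smoothed octagon} \label{s4}

\begin{thrm} \label{thm2}
If (A0)-(A1) hold, then $|K|\geq\sqrt{12}\,\delta_*$. Up to the action of $\SL(2,\R)$,
equality holds for at most one disc.
\end{thrm}

\begin{proof}
Assume $|K|\leq\sqrt{12}\,\delta_*$, that is $A(t,t+1)\leq4A_*$. We show in five steps
that equality holds and that $K$ is determined.\\

\noi\emph{Step 1.} We position the cuts. Take the subdivision of
Proposition~\ref{prop1}, extend it by $t_{r+4}=t_r+1$, and set $v_r:=v(t_r)$ for
$r\in\Z$. Let
\[ \varphi_k:=\frac\pi{12}+\frac{k\pi}2\,,\quad \lambda_k:=e^{i\varphi_k},\quad
   k=0,1,2,3. \]
The sequence $w_r:=\lambda_0^{-r}v_r$ has period four, so there are unique vectors
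$V_k\in\C^2$ such that
\[ w_r=\sum_{k=0}^3i^{kr}V_k,\quad v_r=\sum_{k=0}^3\lambda_k^rV_k. \]
Denote $G_{kl}:=\langle V_k,V_l\rangle$, $S_{kl}:=[V_k,V_l]$, and $x_k:=-G_{kk}$ for
$k=1,2,3$.

The number $S_{01}$ is a continuous function of $t_0$. Replacing $t_0$ by $t_1$ shifts
the sequence $(v_r)$ by one index, by uniqueness of the subdivision. This multiplies
$S_{01}$ by $\lambda_0\lambda_1=e^{2i\pi/3}$. If $S_{01}$ never vanishes, the increment of
its argument between $t_0$ and $t_1$ is continuous in $t_0$ and belongs to
$2\pi/3+2\pi\Z$. It is thus a nonzero constant, and the argument takes all values. In
either case, $t_0$ can be chosen so that
\begin{equation} \label{eq4.1}
  S_{01} \text{ is real and nonpositive.}
\end{equation}

By construction, $\langle w_r,w_r\rangle=1$ and $\Im\langle w_r,w_{r+1}\rangle=\ell$ do
not depend on $r$. Taking Fourier coefficients, the first property gives
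\[ G_{00}=1+x_1+x_2+x_3,\quad G_{01}+G_{12}+G_{23}+G_{30}=0,\quad
   \Re(G_{02}+G_{13})=0. \]
The second one gives $\ell=x_3-x_1$, $G_{01}+G_{12}=G_{23}+G_{30}$ and $\Im G_{02}=0$.
Hence
\begin{equation} \label{eq4.2}
  G_{01}=-G_{12},\quad G_{30}=-G_{23},\quad G_{02}=-\Re G_{13}.
\end{equation}
The mean of the four numbers $W(t_r,t_{r+1})$ is $\hat W=\sum_k\lambda_kG_{kk}$, that is
\begin{equation} \label{eq4.3}
  \hat W=\lambda_0+\frac{\sqrt3-i}{\sqrt2}\,x_1+2\lambda_0x_2
  +\frac{1+i\sqrt3}{\sqrt2}\,x_3.
\end{equation}
By (\ref{eq2.4}), (\ref{eq3.1}) and the assumption on the area,
\begin{equation} \label{eq4.4}
  \Re\hat W\leq1,\quad \Im\hat W\leq A_*<0.260505.
\end{equation}

\noi\emph{Step 2.} We express convexity at the cuts. The points $u_{-r}(t_{r-1})$,
$u_{-r}(t_r)$ and $u_{-r}(t_{r+1})$ are in counterclockwise order on $\partial K$, so
\[ \kappa_r:=\Pi\big(\omega^{-r}(v_r-v_{r-1})\big)\times
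   \Pi\big(\omega^{-r}(v_{r+1}-v_r)\big)\geq0. \]
Expanding by means of (\ref{eq2.1}),
\begin{align*}
  \kappa_r={}&\sum_{k,l}\big(\sin\varphi_k+\sin\varphi_l-\sin(\varphi_k+\varphi_l)\big)
   \,i^{(l-k)r}G_{kl}\\
  &+2\Re\sum_{k<l}\big(\sin\varphi_k-\sin\varphi_l+\sin(\varphi_l-\varphi_k)\big)
   \,i^{(k+l-1)r}S_{kl}.
\end{align*}
Let $\hat\kappa:=\frac14\sum_{r=0}^3\kappa_r$ and $C:=\frac12\sum_{r=0}^3i^{-r}\kappa_r$.
As the $\kappa_r$ are nonnegative,
\begin{equation} \label{eq4.5}
  |C|\leq2\hat\kappa.
\end{equation}
Taking (\ref{eq4.1}) and (\ref{eq4.2}) into account, one has
\begin{align}
  \hat\kappa&=2\Im\hat W-\tfrac12-x_1-x_3+(2-\sqrt2)S_{01}+(2+\sqrt2)\Re S_{23},
  \label{eq4.6}\\
  C&=(\sqrt6-\sqrt2)S_{02}+(\sqrt6+\sqrt2)\bar{S_{13}}+c_-G_{12}-c_+G_{23},
  \label{eq4.7}
\end{align}
where $c_\pm:=2\sqrt3\pm(\sqrt6-\sqrt2)$, so that $0<c_-<2.429$ and $0<c_+<4.5$.\\

\noi\emph{Step 3.} We show that $V_1$, $V_2$ and $V_3$ are small. By (\ref{eq2.4}),
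\[ \Re\langle w_r,w_{r+1}\rangle>0,\quad
   \rho_r:=\Re\langle w_r,w_{r+2}\rangle\in[\sqrt3/2,3\sqrt3/4]. \]
So $V_0$, the mean of the $w_r$, has positive square, and we choose the frame in which
$V_0=(z_0,0)$ with $z_0>0$. Write $V_k=(z_k,n_k)$ and $a_k:=|n_k|$. Then
$x_k=a_k^2-|z_k|^2$, $z_2$ is real by (\ref{eq4.2}), and $n_1=-a_1$ by (\ref{eq4.1}).
Since $V_0+V_2=(w_0+w_2)/2$ and $V_0-V_2=(w_1+w_3)/2$, one has $z_0\pm z_2>0$ and
\[ (z_0+z_2)^2-a_2^2=\frac{1+\rho_0}2\,,\quad (z_0-z_2)^2-a_2^2=\frac{1+\rho_1}2\cdot \]
Thus $\zeta:=z_0-|z_2|$ satisfies $\zeta^2\geq a_2^2+0.933$. Besides,
$z_0|z_2|\leq\sqrt3/32$, whence $z_2^2\leq0.00315$. With $\tau:=a_2/\zeta<1$, the
relations (\ref{eq4.2}) imply
\begin{equation} \label{eq4.8}
  |z_1|\leq\tau a_1,\quad |z_3|\leq\tau a_3,\quad z_0|z_2|\leq(1+\tau^2)a_1a_3.
\end{equation}
In particular $x_1,x_3\geq0$. The first inequality of (\ref{eq4.4}) now gives
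\[ 1.224\,x_1+1.931\,a_2^2+0.707\,x_3\leq0.0402. \]
One deduces, in this order,
\[ \tau^2\leq0.023,\quad x_1\geq0.977\,a_1^2,\quad x_3\geq0.977\,a_3^2,\quad
   a_1a_3+a_2^2\leq0.0223. \]
From (\ref{eq4.8}) and $|S_{23}|\leq a_3(|z_2|+\tau a_2)$, we then get
\begin{equation} \label{eq4.9}
  |z_2|\leq1.06\,a_1a_3,\quad (2+\sqrt2)|S_{23}|\leq3.62\,a_3(a_1a_3+a_2^2).
\end{equation}
Insert this and (\ref{eq4.4}) in (\ref{eq4.6}). As
$3.62\,a_3X-0.977\,a_3^2\leq3.36\,X^2$ for all $X$,
\begin{equation} \label{eq4.10}
  0\leq\hat\kappa\leq0.02101-0.585\,z_0a_1+3.36\,(a_1a_3+a_2^2)^2.
\end{equation}
Hence $a_1\leq0.041$ and $z_2^2\leq0.002\,a_3^2$. The second inequality of (\ref{eq4.4})
then yields
\begin{equation} \label{eq4.11}
  0.517\,a_2^2+1.19\,a_3^2\leq0.001686+0.708\,a_1^2,
\end{equation}
so $a_2\leq0.075$ and $a_3\leq0.05$. Moreover $|z_1|\leq a_2$ and
$z_2^2+|z_3|^2\leq a_3^2$, so that
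\begin{equation} \label{eq4.12}
  z_0^2=1+x_1+x_2+x_3\geq1+a_1^2.
\end{equation}
Going back to (\ref{eq4.10}) and (\ref{eq4.11}) with these bounds, we obtain
\begin{equation} \label{eq4.13}
  \hat\kappa\leq0.0213-0.585\,a_1,\quad a_1\leq0.037,\quad a_3\leq0.048,
\end{equation}
and therefore $\zeta\geq0.998$ and $\tau\leq1.003\,a_2$.

In (\ref{eq4.7}), $|S_{02}|=z_0a_2$ while, by (\ref{eq4.2}) and (\ref{eq4.8}),
\[ |G_{12}|\leq z_0\tau a_1,\quad |G_{23}|\leq z_0\tau a_3,\quad
   |S_{13}|\leq2\tau a_1a_3. \]
So $|C|\geq(1.02-2.44\,a_1-4.52\,a_3)\,a_2$, and (\ref{eq4.5}) gives
\begin{equation} \label{eq4.14}
  1.02\,a_2\leq2\hat\kappa+2.44\,a_1a_2+4.52\,a_2a_3.
\end{equation}
The left-hand side of (\ref{eq4.11}) is at least $1.56\,a_2a_3$, so the last term of
(\ref{eq4.14}) is at most $0.0049+2.06\,a_1^2$. With (\ref{eq4.13}), this leads to
$1.02\,a_2\leq0.0475$, hence
\begin{equation} \label{eq4.15}
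  a_2\leq0.047.
\end{equation}

\noi\emph{Step 4.} We glue the four estimates of the action. As
$|\ell|=|x_3-x_1|\leq0.003$, Proposition~\ref{prop2} applies to each interval
$[t_r,t_{r+1}]$. By (\ref{eqa.2}), $W_*$ is the value of (\ref{eq4.3}) at
$(x_1,x_2,x_3)=(a_*^2,0,0)$, and $\ell_*=-a_*^2$. Averaging over $r$,
\begin{equation} \label{eq4.16}
  0\geq\tfrac14A(t_0,t_4)-A_*\geq
  q_1(a_*^2-x_1)-q_2x_2+q_3x_3-0.6\,(x_3+a_*^2-x_1)^2,
\end{equation}
where $q_1=1.214\ldots$, $q_2=0.439\ldots$ and $q_3=0.774\ldots$ The last term is at most
$0.002\,(x_3+|a_*^2-x_1|)$ in absolute value. Setting $D:=a_*^2-a_1^2\leq a_*^2-x_1$, we
get
\begin{equation} \label{eq4.17}
  0.44\,a_2^2\geq\min(1.21\,D,1.22\,D)+0.75\,a_3^2.
\end{equation}

Convexity provides an inequality in the other direction. Define
\[ F(a):=2\sin\frac\pi{12}-\frac12-(1+\sqrt2)a^2-(2-\sqrt2)a\sqrt{1+a^2}. \]
This function decreases for $a\geq0$, and vanishes at $a_*=0.02707\ldots$ by
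(\ref{eqa.3}). Substitute (\ref{eq4.3}) in (\ref{eq4.6}); the coefficients of $x_1$, $x_2$
and $x_3$ are $-(1+\sqrt2)$, $\sqrt6-\sqrt2$ and $\sqrt6-1$. Using
$x_1\geq a_1^2-0.0014\,a_2^2$ together with (\ref{eq4.9}), (\ref{eq4.12}) and
(\ref{eq4.13}), one finds
\begin{equation} \label{eq4.18}
  0\leq\hat\kappa\leq F(a_1)+1.22\,a_2^2+1.59\,a_3^2.
\end{equation}
In view of (\ref{eq4.13}) and (\ref{eq4.15}), inequality (\ref{eq4.14}) then implies
\begin{equation} \label{eq4.19}
  (0.905-2.44\,a_1)\,a_2\leq2F(a_1)+0.366\,a_3.
\end{equation}

Suppose that $a_1>a_*$. Then $F(a_1)\leq-0.585\,(a_1-a_*)$, so $a_2\leq0.45\,a_3$ by
(\ref{eq4.19}). Now (\ref{eq4.18}) gives $0<0.585\,(a_1-a_*)\leq1.84\,a_3^2$. Thus $a_3>0$
and $D\geq-0.21\,a_3^2$. The left-hand side of (\ref{eq4.17}) is at most $0.09\,a_3^2$ and
its right-hand side is at least $0.49\,a_3^2$, a contradiction.

So $a_1\leq a_*$. In this range,
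\[ F(a_1)\leq(a_*-a_1)(0.653+2.42\,a_1),\quad \sqrt D\geq(a_*-a_1)(1+a_1/a_*), \]
and
\[ \frac{0.653+2.42\,a_1}{0.905-2.44\,a_1}\leq\frac{0.653}{0.905}\,(1+a_1/a_*). \]
Hence (\ref{eq4.19}) gives $a_2\leq1.45\sqrt D+0.44\,a_3$. By Cauchy--Schwarz,
\[ a_2^2\leq\Big(\frac{1.45^2}{1.21}+\frac{0.44^2}{0.75}\Big)(1.21\,D+0.75\,a_3^2)
   \leq2\,(1.21\,D+0.75\,a_3^2). \]
Together with (\ref{eq4.17}), this yields $a_2^2\leq0.88\,a_2^2$. Therefore $a_2=0$, and
then $D=a_3=0$. By (\ref{eq4.8}),
\begin{equation} \label{eq4.20}
  V_0=\big(\sqrt{1+a_*^2},0\big),\quad V_1=(0,-a_*),\quad V_2=V_3=0.
\end{equation}
The right-hand side of (\ref{eq4.16}) vanishes, so $|K|=\sqrt{12}\,\delta_*$.\\

\noi\emph{Step 5.} It remains to see that $K$ is determined in the frame of Step~3. The
$v_r$ are given by (\ref{eq4.20}). By (\ref{eq4.18}), all the $\kappa_r$ vanish, so each
arc $u_{-r}([t_{r-1},t_{r+1}])$ is a segment. On $[t_r,t_{r+1}]$, in the notation of
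\S\ref{s3}, one thus has $b_{-r}=b_{-r-1}=0$. Then $\eta$ is $2b$ times a prescribed
complex number of modulus one, and (\ref{eq3.2}) reads $Y=2P_0b-3b^2$ for a constant
$P_0$ determined by $v_r$ and $v_{r+1}$. The discriminant $P_0^2-3Y$ is nonnegative, so it
can only vanish at $y=0$. As $b$ is continuous and vanishes at $y=\pm h$, it is
determined. So are the curve $v$, up to parameterization, and $\partial K$.
\end{proof}

\begin{crllr}[Reinhardt's conjecture] \label{cor}
Every centrally symmetric convex disc satisfies
\[ \delta(K)\geq\frac{8-4\sqrt2-\ln2}{2\sqrt2-1}\,, \]
with equality if and only if $K$ is an affine image of the smoothed octagon.
\end{crllr}

\begin{proof}
By Theorems~\ref{thm1} and~\ref{thm2}, the minimum of $\delta$ is at least $\delta_*$. The
smoothed octagon has density $\delta_*$, so it is a minimizer. After a dilation, every
minimizer is an equality case of Theorem~\ref{thm2}. Any two of them are therefore
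linearly equivalent.
\end{proof}

\section*{Conclusion}
The smoothed octagon is the unique worst symmetric convex disc for packing the plane. In
terms of the geometry of numbers, $|K|\geq4\delta_*\Delta(K)$, and
$4\delta_*=3.6096\ldots$ is the best constant in the Minkowski--Hlawka theorem for planar
symmetric convex bodies. Since the comparison is made directly with arbitrary admissible
curves, neither the maximum principle nor the analysis of singular and chattering arcs is
required. The argument depends on the one-parameter family of critical hexagons, which is
specific to symmetric discs of the plane. It does not address the worst disc without
central symmetry, or the corresponding problem in dimension three.

\appendix
\section{Constants of the smoothed octagon} \label{sa}
The starred constants are defined by the formulas below; their geometric meaning is not
used in the proofs. Let $k:=1/(2\sqrt2-1)$, and define positive numbers $h_*$, $m_*$,
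$\nu_*$ by
\[ h_*^2=\frac{k(3\sqrt2-4)}8\,,\quad m_*h_*=\frac{k(16-9\sqrt2)}{8\sqrt3}\,,\quad
   \nu_*h_*=\frac{k(6\sqrt2-8)}{8\sqrt3}\cdot \]
Both $(m_*^2-\nu_*^2)h_*^2$ and $(1-h_*^2)h_*^2$ are equal to $k^2(47-32\sqrt2)/32$, and
$m_*/\nu_*=\coth\chi$. The value of $P$ at $(m_*,h_*)$ is therefore $P_*=m_*+2\nu_*$,
whence
\[ P_*h_*=\frac{k\sqrt6}8\,,\quad \xi_*:=\frac{\sqrt3h_*}{P_*}=3-2\sqrt2. \]
As $\operatorname{artanh}\xi_*=(\ln2)/4$,
\[ \Phi(\xi_*)=1-\sqrt2\ln2,\quad \xi_*\Phi'(\xi_*)=\tfrac32\ln2-1. \]
Set
\[ W_*:=1-2h_*^2+2im_*h_*=\frac k4\Big(5\sqrt2+i\,\frac{16-9\sqrt2}{\sqrt3}\Big), \]
$\theta_*:=\arccos(\Re W_*)$ and $\ell_*:=\Im(e^{-i\pi/12}W_*)$. Then
\begin{equation} \label{eqa.1}
  \Im W_*+\tfrac23P_*h_*\Phi(\xi_*)=\frac{k(8-4\sqrt2-\ln2)}{\sqrt{12}}=A_*.
\end{equation}
Define $a_*>0$ by the first of the following relations, which implies the second:
\[ 1+2a_*^2=\frac{k(6-2\sqrt2)}{\sqrt3}\,,\quad
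   2a_*\sqrt{1+a_*^2}=\frac{k(3-2\sqrt2)}{\sqrt3}\cdot \]
One has $e^{i\pi/6}W_*=(1+2a_*^2+i)/\sqrt2$, that is
\begin{equation} \label{eqa.2}
  W_*=e^{i\pi/12}+\frac{\sqrt3-i}{\sqrt2}\,a_*^2,\quad\text{and so}\quad \ell_*=-a_*^2.
\end{equation}
Finally, $2F(a)=\sqrt6-(1+\sqrt2)(1+2a^2)-2(2-\sqrt2)a\sqrt{1+a^2}$, so that
\begin{equation} \label{eqa.3}
  \frac{2\sqrt3}kF(a_*)=(12-3\sqrt2)-(2+4\sqrt2)-(10-7\sqrt2)=0.
\end{equation}

\begin{table}[ht] \centering
\caption{Values of the constants, rounded to six decimals.} \label{tab1}
\medskip
\begin{tabular}{lr@{\qquad}lr} \hline
$A_*$ & $0.260505$ & $a_*$ & $0.027078$\\
$\cos\theta_*$ & $0.966824$ & $\sin\theta_*$ & $0.255444$\\
$\tanh\chi$ & $0.148310$ & $1/\sinh\chi$ & $6.668073$\\
$\xi_*$ & $0.171573$ & $\Phi'(\xi_*)$ & $0.231510$\\
$\gamma$ & $0.019979$ & $2\gamma/(3\sinh\chi)$ & $0.088814$\\
$\alpha$ & $0.903533$ & $\beta$ & $0.469812$\\ \hline
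\end{tabular}
\end{table}

\end{document}
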